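\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{dichotomy}{Dichotomy theorem}
\newtheorem*{mainproblem}{Main problem}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\TI}{\mathrm{TI}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{The isomorphism problem for varieties of tensors}
\author{Claude}
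\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \emph{tensor variety} $X$ is a class of tensors of a fixed type, in all dimensions, that is Zariski closed and stable under linear maps. We determine when isomorphism of tensors in $X$ can be tested efficiently over the real or complex numbers. If $\dim X(\bQ^n)=O(n^2)$, there is a deterministic polynomial-time test. Otherwise, provided $X$ has dense rational points, the problem is at least as hard as general tensor isomorphism. In particular, there are polynomial-time tests for $3$-tensors of bounded slice rank and for cubic forms that exclude a fixed restriction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Deciding whether two tensors differ by a change of basis is a basic problem of computational algebra. The case of $3$-tensors, called tensor isomorphism, is at least as hard as graph isomorphism. It is equivalent under polynomial-time reductions to the isomorphism problems for cubic forms and for several kinds of algebras \cite{as,fgs,gq}. No polynomial-time algorithm for it is known.

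Efficient tests have been found for particular classes. These include modules \cite{cik}, tuples of symmetric or alternating forms \cite{iq}, alternating maps to a two-dimensional space over a finite field \cite{bmw}, and sums of powers of independent linear forms \cite{kayal}. For graphs there are results of a more general kind: isomorphism is in polynomial time on every class that excludes a minor \cite{pon}, and there has been a sustained effort to classify the hereditary classes by complexity \cite{schweitzer}. To our knowledge, nothing comparable was known for tensors, and the complexity was undetermined even for $3$-tensors of bounded slice rank.

This paper gives such a classification in characteristic zero, for tensors of every order and symmetry type. The answer depends only on how fast the dimension of the class grows.

\subsection{Tensor varieties}

A \emph{polynomial functor} $P$ is a finite direct sum of Schur functors over $\bQ$, such as $V\mapsto V^{\otimes d}$ or $V \mapsto \Sym^d V$. For $v\in P(V)$ and a linear map $g\colon V\to W$, we write $gv$ for $P(g)v$ and call it a \emph{restriction} of $v$. A \emph{tensor variety} $X\subset P$ assigns to each $V$ a reduced closed $\bQ$-subvariety $X(V)\subset P(V)$, compatibly with restriction. Throughout, $F$ is $\bR$ or $\bC$ unless we say otherwise.

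\begin{mainproblem}
Fix a tensor variety $X$. Let $\Iso_F(X)$ be the problem of deciding, given $n$ and rational points $v,v'$ of $X(\bQ^n)$, whether $gv=v'$ for some $g\in\GL_n(F)$. For which $X$ can it be solved in polynomial time?
\end{mainproblem}

Tensors are given by listing their coordinates, and time is measured in bit operations. We write $\TI_F$ for the problem of deciding whether two rational tensors in $F^{n_1}\otimes F^{n_2}\otimes F^{n_3}$ lie in one orbit of $\prod_i\GL_{n_i}(F)$.

\begin{example}\label{ex:slice}
Say that a subspace $\Lambda\subset V$ \emph{slices} $f\in V^{\otimes 3}$ if $f$ maps to zero in $(V/\Lambda)^{\otimes3}$. Then $f$ is a sum of $3\dim\Lambda$ products of a vector and a matrix. The closure of the set of tensors sliced by a subspace of dimension $\le r$ is thus a tensor variety of dimension $O(n^2)$.
\end{example}

\begin{example}\label{ex:strength}
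A form has \emph{strength} $\le r$ if it is a sum of $r$ reducible forms. For $r \ge 1$, the closure of the set of such forms of degree $d$ is a tensor variety of dimension $\Theta(n^{d-1})$.
\end{example}

\subsection{Main results}

We say that $X$ has \emph{dense rational points} if the rational points are Zariski dense in each $X(\bQ^n)$. This holds in both examples, and for the closure of any class of rational tensors that is stable under restriction.

\begin{dichotomy}[Theorems~\ref{thm:easy} and~\ref{thm:hard}]
Let $X$ be a tensor variety.
\begin{enumerate}[(a)]
\item If $\dim X(\bQ^n)=O(n^2)$, then $\Iso_F(X)$ is solvable in deterministic polynomial time.
\item If not, and $X$ has dense rational points, then there is a polynomial-time many-one reduction from $\TI_F$ to $\Iso_F(X)$.
\end{enumerate}
\end{dichotomy}

The exponents in the running times depend on $X$.

We use the structure theory of Bik, Draisma, Eggermont and Snowden \cite{bdes}, which parametrizes $X$ by tuples of tensors. In case (a) the parameters are vectors and matrices. One cannot simply compare the parameters of $v$ and $v'$, because they are far from unique.

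\begin{example}
The cubic $\ell_1q_1+\ell_2q_2$ does not change when $(q_1,q_2)$ is replaced by $(q_1+\ell_2\eta,\,q_2-\ell_1\eta)$, for any linear form $\eta$. So the fibers of this parametrization have dimension at least $n$.
\end{example}

Our main structural result, the \emph{uniqueness theorem} (Theorem~\ref{thm:unique}), says that this is essentially the only kind of ambiguity. For a suitable parametrization, two preimages of a general point differ by an element of a fixed finite dimensional group, together with a correction that vanishes when the parameters do.

In case (a) the corrections are linear in $\eta$. We turn them into honest isomorphisms by enlarging the vector space. A criterion in terms of ranks and signatures then lets us search the finite dimensional group. In case (b) the uniqueness theorem recovers a parameter of order at least three up to a small error, and we encode $3$-tensors in a way that tolerates this error.

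\subsection{Applications}

For fixed $r$ and $d$, we obtain polynomial-time isomorphism tests over $\bR$ and $\bC$ for the following objects (Corollary~\ref{cor:apps}):
\begin{itemize}
\item $3$-tensors of slice rank $\le r$;
\item two-step nilpotent Lie algebras whose derived algebra has dimension $\le r$;
\item forms of degree $d$ that are polynomials in $r$ linear and quadratic forms;
\item cubic forms, or alternating trilinear forms, in \emph{any} proper tensor variety;
\item cubic forms that do not have a fixed cubic as a complex restriction.
\end{itemize}

\subsection{Other fields}

We do not prove the dichotomy in positive characteristic, and we do not treat isomorphism over $\bQ$. Over a finite field $F$ of odd order we do settle the case of $3$-tensors of slice rank $\le r$, in randomized time $(n|F|)^{O(r^2)}$; see Theorem~\ref{thm:finite}.

\subsection{Notation}

The letters $P,Q,R$ denote polynomial functors, and $Q_e$ is the part of $Q$ of degree $e$. We call $Q$ \emph{pure} if $Q_0=0$. The letters $B,C,D$ denote finite dimensional affine varieties. Varieties are defined over $\bQ$, and irreducible means irreducible over $\bQ$. Points are complex points unless they are called rational.

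\section{The uniqueness theorem}\label{s:unique}

\subsection{Background}\label{ss:background}

A \emph{morphism} of tensor varieties is a family of polynomial maps that commutes with restriction. A morphism between polynomial functors, possibly with complex coefficients, is called a \emph{transformation}.

Give the coordinates on $Q_j$ weight $j$. The degree $e$ component of a transformation $Q\to P$ is then homogeneous of weight $e$. If $Q$ is pure, it follows that the transformations $Q\to P$ form a finite dimensional vector space, and that an element of $\End(Q)$ is invertible exactly when its linear part is. When $\dim V$ is at least the degrees of $P$ and $Q$, transformations correspond bijectively to $\GL(V)$-equivariant polynomial maps $Q(V)\to P(V)$.

Tensor varieties are equivalent to the affine $\GL$-varieties of \cite{bdes}. We need the following results, which we state in the language of functors.
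\begin{enumerate}[(F1)]
\item \cite{draisma} Tensor varieties in $P$ satisfy the descending chain condition. For each $X\subset P$ there are finitely many polynomials $h_i$ on some $P(\bQ^m)$ such that $v\in X(V)$ if and only if $h_i(\alpha v)=0$ for all $i$ and all linear $\alpha\colon V\to\bQ^m$.
\item \cite[Theorems 5.1, 5.4]{bdes} Let $X$ be irreducible. There are $m$, a non-zero function $h$ on $X(\bQ^m)$, and a pure $R$, with an isomorphism
\[
\{x\in X(\bQ^m\oplus V): h(\mathrm{pr}_{\bQ^m}x)\ne0\}\cong C\times R(V)
\]
natural in $V$, where $C=\{h\neq0\}\subset X(\bQ^m)$. Restricting along $\bQ^m\oplus V\to V$ gives a dominant morphism $\psi\colon C\times R\to X$.
\item \cite[Proposition 6.1]{bdes} Let $D\times R\to B\times Q$ be dominant, with $B,D$ irreducible and $Q,R$ pure. Then $R\cong Q\oplus R'$. After shrinking $D$ and applying an automorphism of $D\times R$ over $D$, the morphism is the product of a map $D\to B$ and the projection onto $Q$.
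\item \cite[Theorem 7.13, Proposition 7.15]{bdes} If $Y\to X$ is dominant and $X$ is irreducible, then every point of $X$ outside some proper tensor subvariety lifts to $Y$.
\item \cite[Propositions 8.2--8.4]{bdes} Let $X$ be irreducible. There is a dominant $\phi\colon B\times Q\to X$, with $B$ irreducible and $Q$ pure, that is \emph{typical}: a morphism to $B\times Q$ is dominant whenever its composite with $\phi$ is. For any typical $\phi$, and $\psi$ as in (F2), there are an irreducible $D$ and dominant morphisms $\kappa\colon D\to C$ and $\chi\colon D\times R\to B\times Q$ with $\phi\circ\chi=\psi\circ(\kappa\times\id)$.
\end{enumerate}

For the rest of this section, $X\subset P$ is irreducible and $\phi\colon B\times Q\to X$ is typical. We write $\phi_b\colon Q\to P$ for $\phi(b,-)$. Replacing $B$ by a non-empty affine open subset keeps $\phi$ typical.

\begin{proposition}\label{prop:growth}
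We have $\dim X(\bQ^n)=O(n^2)$ if and only if $Q$ has degree at most two.
\end{proposition}

\begin{proof}
One direction holds because $\phi$ is dominant. For the other, (F2) gives $\dim X(\bQ^{m+n})=\dim C+\dim R(\bQ^n)$, so $R$ has degree at most two. By (F5) and (F3), $Q$ is a summand of $R$.
\end{proof}

\subsection{Minimal transformations}

Call a transformation $\varphi\colon Q\to P$ \emph{minimal} if every $\nu\in\End(Q)$ with $\varphi\nu=\varphi$ is invertible.

\begin{lemma}\label{lem:minimal}
After shrinking $B$, every $\phi_b$ is minimal.
\end{lemma}

\begin{proof}
The pairs $(b,\nu)$ with $\phi_b\nu=\phi_b$ and $\nu$ not invertible form a closed subset of $B\times\End(Q)$. Suppose that an irreducible component $D$ of it dominates $B$. The morphism $D\times Q\to B\times Q$ given by $(b,\nu,x)\mapsto(b,\nu(x))$ has dominant composite with $\phi$, so it is dominant. By (F3), $\nu$ is invertible at a general point of $D$, a contradiction.
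\end{proof}

From now on we assume that $B$ has been shrunk in this way.

\begin{lemma}\label{lem:origin}
Let $\varphi\colon Q\to P$ be minimal and let $R'$ be pure. Let $\theta\colon Q\oplus R'\to Q$ be a transformation with $\theta(x,0)=x$ and $\varphi(\theta(x,y))=\varphi(x)$ identically. Then $\theta(0,y)=0$.
\end{lemma}

\begin{proof}
Fix a complex vector space $V$ of large dimension. Consider the polynomial maps $\sigma\colon Q(V)\to Q(V)$ such that, for every $e$, the $Q_e$-component of $\sigma(x)-x$ involves only monomials of weight $<e$. They form a unipotent algebraic group. Let $N$ be the closed subgroup defined by $\varphi\sigma=\varphi$. It is connected and normalized by $\GL(V)$, and it contains each $\theta(-,y)$. So it suffices to show that every vector field in the Lie algebra $\mathfrak n$ of $N$ vanishes at the origin.

Suppose not. Evaluation at the origin is an equivariant map $\mathfrak n\to Q(V)$, so its image contains an irreducible subrepresentation $S$ of some $Q_e(V)$. By complete reducibility, there are an equivariant linear map $s\mapsto\xi_s$ from $S$ to $\mathfrak n$ with $\xi_s(0)=s$, and an equivariant projection $p\colon Q(V)\to S$.

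Considering scalar matrices, we see that the $Q_j$-component of $\xi_s$ is homogeneous of weight $j-e$. In particular, its $Q_e$-component is the constant $s$. Let $\sigma_s\in N$ be the time-one flow of $-\xi_s$, which depends polynomially on $s$, and put $\nu(x)=\sigma_{p(x)}(x)$. Then $\nu$ is an equivariant polynomial map with $\varphi\nu=\varphi$ and $p\nu=0$. This contradicts minimality.
\end{proof}

\subsection{Comparing preimages}

\begin{theorem}\label{thm:unique}
There is a proper tensor subvariety $X'\subset X$ with the following property. Suppose that $\phi_b(w)=\phi_{b'}(w')$ is a point of $X(V)\setminus X'(V)$. Then there are an automorphism $\gamma$ of $Q$, a pure $R'$, a transformation $\theta\colon Q\oplus R'\to Q$, and a point $r\in R'(V)$, such that
\[
\phi_b\gamma=\phi_{b'},\qquad \gamma(w')=\theta(w,r),
\]
and such that, identically,
\[
\phi_b(\theta(x,y))=\phi_b(x),\qquad\theta(x,0)=x,\qquad\theta(0,y)=0.
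\]
\end{theorem}

\begin{proof}
Let $Z$ be the reduced fiber product of two copies of $B\times Q$ over $X$. Call a point $(b,w,b',w')$ of $Z$ \emph{good} if there are a pure $R'$, a transformation $\theta_0\colon Q\oplus R'\to Q$, and a point $r$, with $\theta_0(w,r)=w'$ and $\phi_{b'}(\theta_0(x,y))=\phi_b(x)$ identically.

We claim that for each tensor subvariety $Z_1\subset Z$ there is a proper subvariety of $X$ containing the images of all points of $Z_1$ that are not good. We use noetherian induction, and may assume that $Z_1$ is irreducible and dominates $X$. By (F2) there is a dominant $\pi\colon D\times R_1\to Z_1$, with $D$ irreducible and $R_1$ pure. Since $\phi$ is typical, the composite of $\pi$ with the first projection to $B\times Q$ is dominant. By (F3) we may therefore assume that $R_1=Q\oplus R'$ and
\[
\pi(\delta,x,y)=\bigl(b(\delta),\,x,\,b'(\delta),\,\theta_\delta(x,y)\bigr).
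\]
Here $b'$ depends only on $\delta$ because $R_1$ is pure. As $\pi$ lands in $Z$, every point in its image is good. By (F4) the remaining points lie in a proper subvariety of $Z_1$, to which the inductive hypothesis applies. The claim follows.

Let $X'$ be the subvariety obtained for $Z_1=Z$. In the situation of the theorem, both $(b,w,b',w')$ and $(b',w',b,w)$ are good. Let $\theta_0$ be a witness for the first, and put $\gamma_0=\theta_0(-,0)$, so that $\phi_{b'}\gamma_0=\phi_b$. The second similarly gives $\gamma_1$ with $\phi_b\gamma_1=\phi_{b'}$. By minimality $\gamma_1\gamma_0$ is invertible, and hence so is $\gamma_0$. Put $\gamma=\gamma_0^{-1}$ and $\theta=\gamma\theta_0$. The identity $\theta(0,y)=0$ follows from Lemma~\ref{lem:origin}, and the others hold by construction.
\end{proof}

\section{Systems of vectors and matrices}\label{s:systems}

\subsection{Absorbing the corrections}

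In this subsection $F$ may be any field of characteristic different from two. A \emph{system} is an $F$-vector space $V$ with finite ordered lists of elements of $V$, of $V^*$, and of $V\otimes V$. When $F=\bR$ we allow the elements to have complex coordinates; each then stands for its real and imaginary parts.

Let $\ell\in V^a$ and $q\in(V\otimes V)^c$. Let $A_1,\dots,A_k\colon V^a\times V\to(V\otimes V)^c$ be bilinear maps, natural in $V$. Write $e_1,\dots,e_k$ for the standard basis of $F^k$, and $\epsilon_1,\dots,\epsilon_k$ for the corresponding coordinate functions on $V\oplus F^k$. Let $\Sigma(\ell,q)$ be the system on $V\oplus F^k$ consisting of
\[
\ell,\qquad \epsilon_1,\dots,\epsilon_k,\qquad q+\sum_jA_j(\ell,e_j).
\]

\begin{lemma}\label{lem:absorb}
The systems $\Sigma(\ell,q)$ and $\Sigma(\ell',q')$ are isomorphic if and only if there are $g\in\GL(V)$ and $\eta_1,\dots,\eta_k\in V$, all defined over $F$, such that
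\[
\ell'=g\ell,\qquad q'=gq+\sum_jA_j(g\ell,\eta_j).
\]
\end{lemma}

\begin{proof}
The automorphisms of $V\oplus F^k$ that preserve every $\epsilon_j$ are those that restrict to some $g\in\GL(V)$ and send $e_j$ to $e_j+\eta_j$ with $\eta_j\in V$. Such a map sends $q+\sum_j A_j(\ell,e_j)$ to $gq+\sum_j A_j(g\ell,\eta_j)+\sum_j A_j(g\ell,e_j)$.
\end{proof}

An \emph{orthogonal module} is a vector space $M$ with a non-degenerate symmetric bilinear form and a list of operators $a_1,\dots,a_s$. We regard $M$ as a module for the $a_i$ and their adjoints $a_i^*$, and write $H(M,M')$ for the space of module maps. An \emph{isometry} is a module isomorphism that preserves the forms.

\begin{lemma}\label{lem:double}
To each system on a space $V$ one can attach an orthogonal module of dimension $2\dim V+2$, so that two systems are isomorphic if and only if their modules are isometric. The form is fixed, and the entries of the operators are affine linear in the coordinates of the system.
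\end{lemma}

\begin{proof}
Put $E=V\oplus Fe_0$, and let $\epsilon_0$ be the last coordinate. Replace each vector $\ell$ by $\ell\otimes e_0$ and each covector $\epsilon$ by $\epsilon\otimes\epsilon_0$, and add $e_0\otimes e_0$ and $\epsilon_0\otimes\epsilon_0$ to the list. After multiplication by $\pm1$, which acts trivially on these tensors, an isomorphism of such lists fixes $e_0$ and $\epsilon_0$. It then comes from an isomorphism of the original systems.

Now give $M=E\oplus E^*$ the hyperbolic form. As operators take the projection onto $E$, together with the listed tensors viewed as maps $E^*\to E$ or $E\to E^*$. The form-preserving maps that commute with the projection are the maps $g\oplus(g^{-1})^{\mathsf T}$. Such a map intertwines the remaining operators exactly when $g$ matches the tensors.
\end{proof}

\subsection{A numerical criterion}

We return to $F=\bR$ or $\bC$. Let $\rho(M,M')$ be the rank of the quadratic form $f\mapsto\tr(f^*f)$ on $H(M,M')$. When $F=\bR$, let $\sigma(M,M')$ be its signature. The proof below uses the classical passage to an algebra with involution, as does \cite{iq}. Signatures of involutions were studied through such trace forms in \cite{lt}.

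\begin{proposition}\label{prop:criterion}
Over $\bC$, two orthogonal modules $M$ and $M'$ are isometric if and only if
\[
\rho(M,M)+\rho(M',M')=2\rho(M,M').
\]
Over $\bR$, they are isometric if and only if this equality and the same equality for $\sigma$ both hold.
\end{proposition}

\begin{proof}
Necessity is clear. For sufficiency, decompose $M\cong\bigoplus N_i^{m_i}$ and $M'\cong\bigoplus N_i^{m_i'}$ as modules, with the $N_i$ indecomposable and pairwise non-isomorphic. Taking adjoints identifies $H(M,M')$ with $H(M',M)$, so $\rho(M,M')$ is the rank of the trace pairing between these spaces.

Composites $N_i\to N_j\to N_i$ with $i\ne j$ are nilpotent. On the local algebra $\End(N_i)$, the kernel of the trace pairing is the radical, because $\tr(f^{-1}f)\ne0$ for a unit $f$. Hence $\rho(M,M')=\sum d_im_im_i'$, where $d_i$ is the dimension of the residue algebra of $\End(N_i)$. The first equality now reads $\sum d_i(m_i-m_i')^2=0$, so the modules are isomorphic.

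Identify them, and let $A=H(M,M)$. The second form is obtained from the first by a self-adjoint unit $u\in A$, and we must solve $f^*uf=1$ in $A$. Over $\bC$, take for $f$ a polynomial in $u$ whose square is $u^{-1}$.

Over $\bR$, it is enough to solve the equation modulo the radical $J$ of $A$, since a unipotent element has a square root that is a polynomial in it. The quadratic forms attached to $(M,M)$, $(M',M')$ and $(M,M')$ are
\[
\tr(f^*f),\qquad\tr(u^{-1}f^*uf),\qquad\tr(f^*uf).
\]
They descend to $A/J$ and split over its minimal $*$-stable factors. On each simple factor, $\tr$ is a positive multiple of the real part of the matrix trace. If the equation is solvable in a factor, the three forms are equivalent there, and that factor contributes zero to $\sigma(M,M)+\sigma(M',M')-2\sigma(M,M')$.

The equation is always solvable in a pair of simple factors exchanged by $*$. On a simple $*$-stable factor, $*$ is the adjoint for a hermitian or skew-hermitian form $k$ over $\bR$, $\bC$ or $\bH$, and the equation asks whether $k'=ku$ is equivalent to $k$. Such forms are classified by their rank, except for real symmetric, complex hermitian and quaternionic hermitian forms, where the signature is also needed \cite{scharlau}. In these three cases, diagonalizing $k$ and $k'$ shows that
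\[
f\mapsto\operatorname{Re}\tr(k^{-1}\bar f^{\mathsf T}k'f)
\]
has signature $t\sgn(k)\sgn(k')$, with $t=1,2,4$ respectively. The factor therefore contributes $t(\sgn k-\sgn k')^2$. If the total is zero, the equation is solvable in every factor.
\end{proof}

\subsection{Searching over parameters}

\begin{proposition}\label{prop:search}
Fix $k$. Suppose we are given polynomial equations in $z\in\bR^k$, and two systems over $F$ whose coordinates have real and imaginary parts polynomial in $z$. Assume that all these polynomials have rational coefficients and bounded degree. Then one can decide in deterministic polynomial time whether the systems are isomorphic at some solution $z$ of the equations.
\end{proposition}

\begin{proof}
Pass to orthogonal modules by Lemma~\ref{lem:double}. Each of the three spaces in Proposition~\ref{prop:criterion} is the kernel of a matrix $L(z)$ of polynomial size, and the trace form is the restriction of a fixed symmetric matrix $\tau$. The matrix
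\[
\begin{pmatrix}\tau&L(z)^{\mathsf T}\\ L(z)&0\end{pmatrix}
\]
is congruent to the direct sum of this restriction, a hyperbolic form of rank $2\operatorname{rank}L(z)$, and a zero form. Taking $\tau=0$ recovers $\operatorname{rank}L(z)$. Also, the rank of a complex quadratic form is half the rank of its real part. The criterion thus depends only on the ranks and signatures of a bounded number of real symmetric matrices with entries in $\bQ[z]$.

By Descartes' rule, these numbers are determined by the signs of the coefficients of the characteristic polynomials. The coefficients are polynomials in $z$ of polynomially bounded degree, and can be computed by interpolation. For polynomials in a fixed number of variables, all realizable sign conditions can be listed in polynomial time \cite[Chapter 13]{bpr}. We list them for the coefficients and the given equations together, and test the criterion on each.
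\end{proof}

\section{Varieties of quadratic growth}

\subsection{Computing preimages}

\begin{lemma}\label{lem:sparse}
Fix a polynomial $h$ on $P(\bQ^m)$. Given a rational $v\in P(\bQ^n)$, one can in polynomial time find $\alpha\colon\bQ^n\to\bQ^m$ with $h(\alpha v)\ne0$, or determine that there is none. In particular, membership in a fixed tensor variety is decidable in polynomial time.
\end{lemma}

\begin{proof}
The degree of $\alpha\mapsto h(\alpha v)$ is at most a constant $e$. If this polynomial is non-zero, choose one of its monomials and set all other variables to zero. The result is non-zero at some point with entries in $\{0,\dots,e\}$. So it suffices to try the $n^{O(1)}$ such matrices with at most $e$ non-zero entries. The last statement follows from (F1).
\end{proof}

Let $X$ be irreducible. Take $\phi$ as in \S\ref{s:unique}, and $h,\psi,\kappa,\chi$ as in (F2) and (F5). After multiplying $h$ by a non-zero function and shrinking $D$ accordingly, we may assume that $\kappa$ is surjective.

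\begin{lemma}\label{lem:preimage}
Given a rational $v\in X(\bQ^n)$ and a rational $\alpha$ with $h(\alpha v)\ne0$, one can compute in polynomial time a rational point $(c,a)\in C\times R(\bQ^n)$ such that $\phi(\chi(\delta,a))=v$ for every $\delta\in\kappa^{-1}(c)$.
\end{lemma}

\begin{proof}
Restrict $v$ along $(\alpha,\id)\colon\bQ^n\to\bQ^m\oplus\bQ^n$, and let $(c,a)$ be the image of the result under the isomorphism in (F2). Then $\psi(c,a)=v$. That isomorphism is given by fixed transformations divided by a fixed power of $h$, since morphisms to a polynomial functor extend from closed subvarieties \cite[Proposition 6.6]{bdes}. It can therefore be evaluated in polynomial time.
\end{proof}

\subsection{The algorithm}

\begin{theorem}\label{thm:easy}
If $\dim X(\bQ^n)=O(n^2)$, then $\Iso_F(X)$ is solvable in deterministic polynomial time.
\end{theorem}

\begin{proof}
By noetherian induction, assume the result for all proper subvarieties of $X$. For any fixed proper subvariety $Y$, we can then handle all inputs with $v$ or $v'$ in $Y$: if both lie in $Y$ we use the algorithm for $Y$, and otherwise the answer is no. So we may assume that $X$ is irreducible. We may also assume that $v$ and $v'$ lie outside the subvariety $X'$ of Theorem~\ref{thm:unique}, and outside the subvariety on which $h(\alpha v)=0$ for all $\alpha$. Compute $(c,a)$ and $(c',a')$ for $v$ and $v'$ by Lemmas~\ref{lem:sparse} and~\ref{lem:preimage}.

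By Proposition~\ref{prop:growth}, a point of $Q(V)$ is a pair $(\ell,q)$, where $\ell$ is a tuple of vectors and $q$ is a tuple of symmetric or skew-symmetric elements of $V\otimes V$. Let $\mathcal A$ be the finite dimensional complex vector space of natural bilinear maps $Q_1(V)\times V\to Q_2(V)$, and put $k=2\dim\mathcal A$. For $b\in B$, let $\mathcal A_b$ consist of those $A\in\mathcal A$ for which
\[
\phi_b(\ell,q+A(\ell,\eta))=\phi_b(\ell,q)
\]
identically. This is a complex linear subspace.

Consider parameters $\delta,\delta'\in D$, $\gamma\in\End(Q)$, and $A_1,\dots,A_k\in\mathcal A$. Write $\chi(\delta,a)=(b,w)$ and $\chi(\delta',a')=(b',w')$. Impose the polynomial equations
\begin{equation}\label{eq:constraints}
\kappa(\delta)=c,\qquad\kappa(\delta')=c',\qquad\phi_b\gamma=\phi_{b'},\qquad A_1,\dots,A_k\in\mathcal A_b.
\end{equation}
We claim that $v$ and $v'$ are isomorphic over $F$ if and only if $\Sigma(w)\cong\Sigma(\gamma(w'))$ at some solution of \eqref{eq:constraints}. The number of real parameters and the degrees involved depend only on $X$, so the theorem follows from the claim and Proposition~\ref{prop:search}.

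Suppose the systems are isomorphic, and write $w=(\ell,q)$. By Lemma~\ref{lem:absorb}, there are $g\in\GL_n(F)$ and $\eta_j\in F^n$ with
\begin{equation}\label{eq:match}
\gamma(w')=\Bigl(g\ell,\ gq+\sum_jA_j(g\ell,\eta_j)\Bigr).
\end{equation}
Hence $v'=\phi_{b'}(w')=\phi_b(\gamma(w'))=\phi_b(gw)=gv$.

Conversely, suppose $gv=v'$. Choose any $\delta$ and $\delta'$ above $c$ and $c'$. Theorem~\ref{thm:unique}, applied to $(b,gw)$ and $(b',w')$, gives $\gamma$, $\theta$ and $r$ with $\phi_b\gamma=\phi_{b'}$ and $\gamma(w')=\theta(gw,r)$. Because $\theta(x,0)=x$ and $\theta(0,y)=0$, every monomial of $\theta(x,y)-x$ involves both $x$ and $y$. As $Q$ has degree at most two, this forces
\[
\theta((\ell,q),y)=\Bigl(\ell,\ q+\sum_iA^{(i)}(\ell,y_i)\Bigr),
\]
where the $y_i$ are the vector components of $y$ and $A^{(i)}\in\mathcal A$. Setting all but one $y_i$ to zero shows that $A^{(i)}\in\mathcal A_b$.

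Choose $A_1,\dots,A_k$ spanning $\mathcal A_b$ over $\bR$. Splitting the vector components of $r$ into real and imaginary parts, we obtain \eqref{eq:match} with $\eta_j\in\bR^n$. Lemma~\ref{lem:absorb} now gives the claim.
\end{proof}

\section{Varieties of faster growth}

In this section, isomorphism of tensors in a product $V_1\otimes\dots\otimes V_d$ refers to the group $\prod_i\GL(V_i)$ over $F$. We mark subspaces by the ranks of contractions, an idea taken from the reductions in \cite{fgs,gq}. Here the marking must also survive a perturbation.

\subsection{A cancellation lemma}

For $K\in W_1\otimes W_2\otimes W_3$ and a vector space $E$, we regard $K\otimes\id_E$ as an element of $(W_1\otimes E)\otimes(W_2\otimes E^*)\otimes W_3$.

\begin{lemma}\label{lem:cancel}
Let $K,K'\in W_1\otimes W_2\otimes W_3$, let $s=\dim W_1+\dim W_2$, and let $u\ge0$. Suppose that $\dim E>us^2$ and
\[
K\otimes\id_E=(G_1\otimes G_2\otimes1)(K'\otimes\id_E)+z,
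\]
where $G_1,G_2$ are invertible and $z\in Y_1\otimes Y_2\otimes W_3$ with $\dim Y_i\le u$. Then $K$ and $K'$ are isomorphic.
\end{lemma}

\begin{proof}
Put $m=\dim E$. Using a basis of $W_3$, view all tensors as representations of a Kronecker quiver, so that $K\otimes\id_E=K^{\oplus m}$.

There are subspaces $E_1\subset E$ and $E_2\subset E^*$, of total dimension at most $us$, with $Y_i\subset W_i\otimes E_i$. Let $E'$ be a complement of $E_1\cap E_2^\perp$ in $E_2^\perp$, and let $E''\supset E_1$ be a complement of $E'$ in $E$. Then $\dim E'\ge m-us$, and $z$ lies in $(W_1\otimes E'')\otimes(W_2\otimes E''^*)\otimes W_3$. Thus $K\otimes\id_{E'}$ is a direct summand of $K\otimes\id_E-z\cong K'^{\oplus m}$.

Suppose an indecomposable representation has multiplicities $k$ in $K$ and $k'$ in $K'$. Since $k\le s$, the Krull--Schmidt theorem gives $mk'\ge(m-us)k>m(k-1)$. So $k'\ge k$, and $K$ is a summand of $K'$. Their dimensions agree, so they are isomorphic.
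\end{proof}

With $u=0$, the lemma allows us to cancel a non-zero identity tensor joining any two factors of a $d$-tensor. Indeed, we first apply the given maps on the other $d-2$ factors, and then merge those factors into $W_3$.

\subsection{A robust encoding}

\begin{proposition}\label{prop:encode}
Fix a Schur functor $S$ of degree $d\ge3$ and an integer $u\ge0$. To each non-zero concise rational $3$-tensor $T$ one can attach, in polynomial time, a rational tensor $f_T\in S(V)$, where $V$ depends only on the format of $T$. For $T,T'$ of the same format, the following hold over $F$.
\begin{enumerate}[(a)]
\item If $T\cong T'$, then $f_T$ and $f_{T'}$ are in the same $\GL(V)$-orbit.
\item Suppose $f_T=c\,Gf_{T'}+z$, where $c$ is a scalar, $G\colon V\to V$ is linear, and $z\in S(Y)$ for a subspace $Y\subset V$ of dimension $\le u$. Then $T\cong T'$.
\end{enumerate}
\end{proposition}

Here \emph{concise} means that every contraction of $T$ with a non-zero covector is non-zero.

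\begin{proof}
\emph{Step 1: the construction.} Tensor $T$ with an identity of size $u+1$ joining its second and third factors. By Lemma~\ref{lem:cancel}, this does not affect isomorphism. So we may assume that $T\in A_1\otimes A_2\otimes A_3$, and that contraction with any non-zero element of $A_1^*$ gives a matrix of rank $>u$. Put $A_j=F$ for $3<j\le d$. Let $n=\max_j\dim A_j$ and $N=dn+u+1$.

Choose spaces $E_2,\dots,E_d$ of dimensions
\[
m_j=N^{d+1-j}\quad(3\le j\le d),\qquad m_2=4N(u+1)n^2(m_3\cdots m_d)^2.
\]
Put $t_1=1$, and $t_j=m_2\cdots m_d/m_j$ for $j\ge2$. Since $d\ge3$, we have $t_{j+1}\ge Nt_j$ for $1 \le j<d$. Define
\[
V_1=A_1\otimes E_2\otimes\dots\otimes E_d,\qquad V_j=A_j\otimes E_j^*\quad(j\ge2),\qquad V=V_1\oplus\dots\oplus V_d,
\]
\[
\widehat T=T\otimes\id_{E_2}\otimes\dots\otimes\id_{E_d}\in V_1\otimes\dots\otimes V_d\subset V^{\otimes d}.
\]
Realize $S(V)\subset V^{\otimes d}$ as the image of a Young symmetrizer, in which the identity permutation has coefficient one. Let $f_T$ be the image of $\widehat T$. Then $\dim V=n^{O(1)}$, and (a) is clear.

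\emph{Step 2: contractions.} For $\xi\in V^*$, let $\omega_T(\xi)$ be the least dimension of a subspace $Y'\subset V$ such that $Y'^{\otimes(d-1)}$ contains all $d$ contractions of $f_T$ with $\xi$. Write $\xi_j$ for the component of $\xi$ in $V_j^*$, and $\widehat T(\xi_j)$ for the contraction of $\widehat T$ with it. We claim:
\begin{enumerate}[(i)]
\item if $\xi\in V_j^*$ is a decomposable tensor, then $\omega_T(\xi)\le dn\,t_j$;
\item if $\xi_j\ne0$, then $\omega_T(\xi)\ge t_j$ and $\omega_T(\xi)>u$.
\end{enumerate}
For (i), the contractions of $f_T$ are combinations of permutations of $\widehat T(\xi)$. This tensor is supported, in each factor, on a subspace of dimension at most $nt_j$.

For (ii), contract $f_T$ with $\xi$ in slot $j$, and project each remaining slot $i$ onto $V_i$. Only the identity permutation survives, and the result is $\widehat T(\xi_j)$. So $\omega_T(\xi)$ is at least the rank of $\widehat T(\xi_j)$ along any one factor. If $j=1$, the rank along $V_2$ exceeds $u$ by our assumption on $T$. If $j\ge2$, conciseness shows that $\widehat T(\xi_j)$ is a non-zero tensor times $\bigotimes_{i\ne1,j}\id_{E_i}$. Its rank along $V_1$ is then at least $t_j\ge N>u$.

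\emph{Step 3: proof of (b).} If $c=0$ or $G^{\mathsf T}\xi=0$, then $\omega_T(\xi)\le u$. By (ii), it follows that $c\neq0$ and $G$ is invertible. Hence $\omega_{T'}(G^{\mathsf T}\xi)\le\omega_T(\xi)+u$ for all $\xi$. For decomposable $\xi\in V_j^*$ with $j<d$, the right side is at most $dn\,t_j+u<t_{j+1}$. These covectors span $V_j^*$, so (ii) gives
\[
G^{\mathsf T}(V_j^*)\subset V_1^*\oplus\dots\oplus V_j^*.
\]
Thus $G$ is block triangular, with invertible diagonal blocks $G_j$.

Project the equation in (b) onto $V_1\otimes\dots\otimes V_d$. The only permutation $\sigma$ with $\sigma(j)\le j$ for all $j$ is the identity, so we get
\[
\widehat T=c\,(G_1\otimes\dots\otimes G_d)\widehat{T'}+z',
\]
where $z'$ is supported on a subspace of dimension $\le u$ in each factor. Absorb $c$ into $G_1$. Since $m_2>u(nt_2+n)^2$, Lemma~\ref{lem:cancel} removes $\id_{E_2}$ together with the error $z'$. The same lemma with $u=0$ then removes $\id_{E_3},\dots,\id_{E_d}$. Therefore $T\cong T'$.
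\end{proof}

\subsection{The reduction}

\begin{theorem}\label{thm:hard}
Suppose that $X$ has dense rational points and that $\dim X(\bQ^n)$ is not $O(n^2)$. Then there is a polynomial-time many-one reduction from $\TI_F$ to $\Iso_F(X)$.
\end{theorem}

\begin{proof}
Each irreducible component of $X$ has dense rational points. This is clear in large dimension, and follows in smaller dimension by restriction. So we may assume that $X$ is irreducible. Take $\phi$ and $X'$ as in \S\ref{s:unique}, and $\psi,\kappa,\chi$ as in (F2) and (F5). By Proposition~\ref{prop:growth}, $Q$ has degree $d\ge3$.

By (F3), for general $\delta\in D$ the transformation $\chi_\delta\colon R\to Q$ has surjective linear part. Rational points are dense in $C$, and $\psi$ is dominant. So we can fix a rational $c_0\in C$, such a point $\delta$ above $c_0$, a space $U=\bQ^u$, and a rational $a_0\in R(U)$ with $\psi(c_0,a_0)\notin X'(U)$.

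Choose a Schur summand $S$ of $R_d$ on which the linear part of $\chi_\delta$ is non-zero, and call the resulting injection $L\colon S\to Q$. With $f_T$ as in Proposition~\ref{prop:encode}, define the rational point
\[
v_T=\psi(c_0,a_0+f_T)\in X(U\oplus V).
\]
It is computable in polynomial time. It lies outside $X'$, because it restricts to $\psi(c_0,a_0)$. If $T\cong T'$, then $v_T\cong v_{T'}$.

For the converse, note that a coordinate of weight $d$ can occur only linearly in a transformation to $Q$. Therefore $v_T=\phi_b(w_0+Lf_T)$, where $(b,w_0)=\chi(\delta,a_0)$ and $w_0\in Q(U)$. Suppose that $T$ and $T'$ have the same format, and that $v_T=gv_{T'}$ with $g$ invertible over $F$. Theorem~\ref{thm:unique} gives
\[
\theta(w_0+Lf_T,r)=g\,\gamma(w_0+Lf_{T'})=g\bigl(\gamma(w_0)+L'f_{T'}\bigr)
\]
for some natural linear map $L'\colon S\to Q$.

Restrict along the projection $\pi\colon U\oplus V\to V$. Since $\pi w_0=0$ and $Lf_T$ has top degree, the left side becomes
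\[
\theta(Lf_T,\pi r)=Lf_T+\theta(0,\pi r)=Lf_T.
\]
Now apply a natural linear left inverse of $L$. By Schur's lemma we obtain
\[
f_T=c\,Gf_{T'}+z,\qquad G=\pi g|_V,\qquad z\in S(\pi g(U)),
\]
with $c$ and $z$ complex. If $F=\bR$, take real parts; this is harmless because $G$ and the subspace $\pi g(U)$ are real. Proposition~\ref{prop:encode}(b) gives $T\cong T'$.

Finally, given an instance of $\TI_F$, make both tensors concise by linear algebra. If one is zero or their formats differ, the answer is known, and we output a fixed instance with that answer. Otherwise we output $(v_T,v_{T'})$.
\end{proof}

\section{Examples and applications}

\subsection{Real and complex tensors}

To compare the two kinds of group action, regard $T\in V_1\otimes V_2\otimes V_3$ as an element of $V^{\otimes3}$, where $V=V_1\oplus V_2\oplus V_3$. An element of $\GL(V)$ carrying $T$ to $T'$ maps the support of $T$ in each slot isomorphically onto that of $T'$. So $T$ and $T'$ are in one $\GL(V)$-orbit exactly when they are in one orbit of $\prod_i\GL(V_i)$. If $T$ has slice rank $\le r$, it is sliced by a subspace of dimension $\le r$, in the sense of Example~\ref{ex:slice}.

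\begin{corollary}\label{cor:apps}
Fix $r$, $d$, and a cubic form $f_0$. For rational inputs, isomorphism over $F$ is decidable in deterministic polynomial time in each of the following classes.
\begin{enumerate}[(a)]
\item Tensors of order three and slice rank $\le r$.
\item Two-step nilpotent Lie algebras whose derived algebra has dimension $\le r$.
\item Forms of degree $d$ that are, over $\bC$, polynomials in $r$ forms of degree at most two.
\item Any fixed proper tensor variety in $\Sym^3$ or $\bigwedge^3$.
\item Cubic forms that do not have $f_0$ as a restriction over $\bC$.
\end{enumerate}
\end{corollary}

\begin{proof}
In each case we apply Theorem~\ref{thm:easy}. For (a), use Example~\ref{ex:slice} and the discussion above.

In (b), a Lie algebra $\mathfrak g$ is determined by its bracket in $\bigwedge^2W^*\otimes Z$, up to $\GL(W)\times\GL(Z)$, where $Z=[\mathfrak g,\mathfrak g]$ and $W=\mathfrak g/Z$. As an element of $(W^*\oplus Z)^{\otimes3}$ the bracket is sliced by $Z$, and the same argument with supports applies.

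The forms in (c) lie in the image of a morphism defined over $\bQ$ with $O(n^2)$ parameters. In (d), each irreducible component is dominated by some $B\times Q$ with $Q$ of degree at most two \cite[Theorem 5.4(d)]{bdes}. The forms in (e) have bounded strength, by the universality theorem of Kazhdan and Ziegler \cite{kz}; see also \cite{bdde}. So Example~\ref{ex:strength} applies.
\end{proof}

\subsection{Finite fields}

In order three, the parametrization can be found by a direct search. Structural results on the set of minimal slice decompositions appear in \cite{kp,karam}. We need only the following enumeration.

\begin{lemma}\label{lem:list}
Let $F$ be a finite field, let $V=F^n$, let $f\in V^{\otimes3}$, and let $r \ge 1$. In time $(n|F|)^{O(r^2)}$ one can compute a list of subspaces slicing $f$ that includes all inclusion-minimal ones of dimension $\le r$.
\end{lemma}

\begin{proof}
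Suppose that $\Lambda$ slices $f\ne0$ and has dimension $\le r$. Then $\Lambda^\perp$ has a basis of covectors with at most $r+1$ non-zero coordinates. Extend it to a basis of $V^*$ using coordinate covectors.

Among the triples of basis elements on which $f$ is non-zero, choose one with as many entries in $\Lambda^\perp$ as possible. Some entry lies outside $\Lambda^\perp$. Contracting $f$ with the other two entries gives a non-zero vector, which by maximality is killed by $\Lambda^\perp$ and so lies in $\Lambda$.

There are $(n|F|)^{O(r)}$ contractions of $f$ with two covectors this sparse. For each non-zero one, pass to the quotient of $V$ by it and repeat, to depth at most $r$. Whenever the image of $f$ becomes zero, record the kernel of the quotient map. Along some branch the recorded subspace is contained in $\Lambda$, and it equals $\Lambda$ if $\Lambda$ is minimal.
\end{proof}

\begin{theorem}\label{thm:finite}
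Let $F$ be a finite field of odd order and let $r \ge 1$. For tensors in $(F^n)^{\otimes3}$ that are sliced by subspaces of dimension $\le r$, isomorphism under $\GL_n(F)$ is decidable in randomized time $(n|F|)^{O(r^2)}$. The same bound holds for isomorphism of $3$-tensors of slice rank $\le r$.
\end{theorem}

\begin{proof}
Let $f,f'$ be the inputs. By Lemma~\ref{lem:list}, find a basis $\ell$ of a subspace of least dimension slicing $f$. By linear algebra, write $f=\sum_{a,i}\ell_a\otimes_iq_{a,i}$, where $q_{a,i}\in V\otimes V$ and $\otimes_i$ inserts the vector in slot $i$.

Extend $\ell$ to a basis of $V$. The map $q\mapsto f$ then sends basis elements to basis elements, so its kernel is spanned by differences of basis elements with the same image. Hence the solution $q$ is unique up to the following corrections. Take a tensor with $\ell_a$ in slot $i$, with $\ell_b$ in slot $j\neq i$, and with an arbitrary vector $\eta$ in the third slot, and move it from the $(a,i)$ term to the $(b,j)$ term. These corrections are given by $O(r^2)$ natural bilinear maps $A(\ell,\eta)$, which we use to define $\Sigma(\ell,q)$.

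Run over all ordered bases $\ell'$ of all subspaces of the same dimension in the list for $f'$, and compute a corresponding $q'$ for each. If $gf=f'$, then $g\ell$ is one of these bases. So by Lemma~\ref{lem:absorb}, $f\cong f'$ if and only if $\Sigma(\ell,q)\cong\Sigma(\ell',q')$ for one of them.

By Lemma~\ref{lem:double}, each comparison is an isometry problem for orthogonal modules $(M,\beta,a_1,\dots,a_s)$. On $M\oplus M$, take the symmetric forms $\beta\oplus0$ and $0\oplus\beta$, together with
\[
((x,y),(x',y'))\mapsto\beta(x,ay')+\beta(x',ay)\qquad(a=1,a_1,\dots,a_s).
\]
A simultaneous congruence preserves the radicals of the first two forms, so it is $g_1\oplus g_2$ with both $g_i$ preserving $\beta$. The form with $a=1$ forces $g_1=g_2$, and the remaining forms say that $g_1$ intertwines the operators. Ivanyos and Qiao \cite{iq} proved that simultaneous congruence of tuples of symmetric matrices over a finite field of odd order is decidable in randomized polynomial time. This gives the first statement. The second follows by embedding $V_1\otimes V_2\otimes V_3$ in $V^{\otimes 3}$ as before.
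\end{proof}

\end{document}
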